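\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsfonts,mathrsfs}
\usepackage{fullpage}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\herm}[1]{\mathfrak{h}_N^{#1}}
\newcommand{\tor}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\avg}{\mathbf{E}}
\newcommand{\en}{\mathsf{e}}
\newcommand{\cost}{\mathcal{E}}
\newcommand{\size}{\mathcal{N}}
\newcommand{\wq}{\mathsf{Q}}
\newcommand{\jac}{\mathscr{J}}
\newcommand{\yop}{\mathcal{Y}}
\newcommand{\rest}{\mathcal{R}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
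\begin{document}
\title{Matrix field theories at arbitrary coupling and the large $N$ limit of the vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the vacuum energy density of a renormalized Hermitian multi-matrix field theory, divided by $N^2$, converges as the rank $N$ tends to infinity. This holds for every coercive polynomial interaction in two spacetime dimensions and every coercive even quartic interaction in three, in finite and in infinite volume, with no assumption of smallness or convexity. The ultraviolet, infinite volume and large $N$ limits may be taken simultaneously, and the limit is given by a renormalized variational principle for the free Fisher information. As applications, we show that the condensates converge at almost every coupling, and that the vacuum on a torus converges to a master field after a generic bounded perturbation.
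\end{abstract}
\maketitle
\small
\tableofcontents
\normalsize

\section{Introduction}

In this paper we will prove that 't~Hooft's large $N$ limit \cite{tHooft} of the vacuum energy exists, at every value of the coupling constants, for the matrix versions of the $P(\phi)_2$ and $\phi^4_3$ quantum field theories. The noncommutative effective field theories of Hamilton \cite{HamNC} describe the large $N$ behavior of such models one Feynman diagram at a time. Our concern is with the models themselves, including the strongly coupled and multi-well regimes that the diagrams do not describe.

\subsection{Background}

\subsubsection{The large $N$ correspondence}

In \cite{HamNC,HamBV}, Costello's theory of renormalization \cite{Costello} is lifted to noncommutative geometry. One noncommutative interaction, with one set of counterterms, then produces a renormalized matrix field theory at each rank $N$. If we put $\hbar=1/N$, these interactions become $N^2$ times polynomials in normalized traces, with coefficients depending on $N^{-2}$. At each order in the coupling the limit $N\to\infty$ therefore exists, and it selects the planar ribbon graphs.

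This is a statement about formal power series. The large $N$ limit is mainly of interest as an approximation at strong coupling, and there even its existence is a problem. The theories at different ranks are not related by any evident map. Taking direct sums of matrices does not lead to subadditivity, since a direct sum omits most of the $N^2$ degrees of freedom. Compactness can at best produce limits along subsequences.

\subsubsection{Earlier results on the existence of the limit}

For integrals over several matrices, the limit is known to exist at small coupling \cite{GMS}, under convexity hypotheses \cite{GuiShl,JNP}, for interactions that reduce to spherical integrals \cite{Guionnet}, and in certain low temperature regimes \cite{GMSlow}. The convergence theorem of \cite{GJNP} for matrix control problems also assumes convexity. The general case is tied to the unfinished large deviation program of \cite{BCG}; see \cite{DiezJekel} for a recent account. The natural candidate for the answer, in terms of the non-microstates free entropy, is now known to be wrong in general \cite{OpenAI,JekelCounter}.

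Among quantum theories, the quantum mechanics of one matrix \cite{BIPZ} and two-dimensional Yang--Mills theory \cite{Levy} are exactly solvable. Lattice gauge theory has been treated in the range of its strong coupling expansion \cite{Chatterjee}. Stochastic quantization has been used to study the large $N$ limit of vector models \cite{SSZZ}, and there is a local solution theory for noncommutative stochastic equations \cite{CHP}. We know of no published result that gives the limit at arbitrary coupling for a matrix field theory requiring renormalization.

There is, however, a long-standing prediction. Following the collective field theory of Jevicki--Sakita \cite{JevSak} and the work of Yaffe \cite{Yaffe}, Agarwal, Akant, Krishnaswami and Rajeev \cite{AAKR} argued that the planar vacuum minimizes the sum of the potential energy and a multiple of Voiculescu's free Fisher information $\Phi^*$. We will prove a renormalized form of this principle, in which the infimum runs over those laws that can be approximated by matrices.

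\subsubsection{The main theorem}

Let space be a flat torus $\tor$ of dimension $n\in\{1,2\}$, with side lengths $L=(L_1,\ldots,L_n)$, $L_i\geq1$. We consider $q$ Hermitian matrix fields with Euclidean action
\[ N^2\int_{\mathbb{R}\times\tor}\tr\Bigl(\tfrac12\sum_{i=1}^q\bigl(|\mathrm{d}\phi_i|^2+m^2\phi_i^2\bigr)+P(\phi_1,\ldots,\phi_q)\Bigr), \]
where $\tr$ is the normalized trace and $m>0$. The polynomial $P$ is required to have a coercive leading term, and to be even and quartic if $n=2$; see Definition \ref{def_interaction}. We impose a cutoff $\Lambda$ on the spatial momenta and add the usual counterterms. Let $\en(N,\Lambda,L)$ be the lowest eigenvalue of the resulting Hamiltonian, divided by $N^2|\tor|$.

\begin{theorem}\label{thm_main}
For every such interaction the following statements hold.
\begin{enumerate}
\item\label{itm_uniform}
The limit $\en(N,L):=\lim_{\Lambda\to\infty}\en(N,\Lambda,L)$ exists, and for some $\delta>0$ the error is $O(\Lambda^{-\delta})$, uniformly in $N$ and $L$. If some or all of the side lengths tend to infinity, then $\en(N,L)$ converges uniformly in $N$. This defines $\en(N,L)$ for all $L\in[1,\infty]^n$.
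\item\label{itm_limit}
For every $L\in[1,\infty]^n$ the 't~Hooft limit
\[ \en(\infty,L):=\lim_{N\to\infty}\en(N,L) \]
exists and is finite. The same limit is obtained if $N$, $\Lambda$ and the growing side lengths tend to infinity together, at arbitrary relative rates.
\item\label{itm_formula}
If all the side lengths are finite, then
\[ \en(\infty,L)=\lim_{\Lambda\to\infty}\frac{1}{|\tor|}\inf_{\tau}\Bigl[\tfrac18\Phi^*(\tau)+U_{\infty,\Lambda}(\tau)\Bigr]. \]
Here $\tau$ runs over the matricial laws of the Fourier modes below the cutoff, and $U_{\infty,\Lambda}$ is the planar part of the renormalized potential \eqref{eqn_potential}.
\end{enumerate}
\end{theorem}

Under the usual exchange of Euclidean time with a compact direction, cf. \cite{HoeghKrohn}, a finite side length plays the role of an inverse temperature. We deduce from Theorem \ref{thm_main} that the condensates converge at almost every coupling (Corollary \ref{cor_condensates}). We also obtain a master field, and large $N$ factorization, for generic bounded perturbations of the theory (Theorem \ref{thm_master}).

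Our proof gives no rate of convergence in $N$. We do not claim that the planar vacuum of the unperturbed theory is unique, and we do not compare the limit with the sum of the planar diagrams. Gauge fields and fermions are not treated.

\subsubsection{The method}

Suppose first that there are finitely many modes. A configuration with good moments at one rank yields, by direct sums, a configuration with nearly the same moments at every much larger rank. We let this configuration diffuse for a long Euclidean time $T$, while steering it so that its moments hardly move. The steering costs $\Phi^*/8$ per unit time. The atypical initial condition costs only $O(\log T)$, and so it does not affect the ground state energy. The difficulty is that the ideal drift is merely square integrable. We overcome this by finding bounded polynomial drifts along which $\Phi^*$ almost does not increase. The argument needs an infinite time direction, and it says nothing about zero-dimensional matrix integrals.

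We must then remove the cutoffs uniformly in $N$. At $N=1$, the stability of these theories is due to Nelson \cite{Nelson} and Glimm--Jaffe \cite{GlimmJaffe}; see also \cite{Guerra,BarGun}. We adapt the variational method of Barashkov--Gubinelli \cite{BarGub}, from which we take the idea of completing the square twice. Our controls are adapted to Euclidean time instead of to a scale parameter, so that the first shift is a form of Glimm's dressing transformation \cite{Glimm}. This has two advantages. We may truncate the eigenvalues of a control, and we may replace paraproducts by conditioning on the past, in the spirit of \cite{Le}. Almost every estimate then reduces to H\"older's inequality, which does not depend on $N$.

\subsection{Layout of the paper}

Section \ref{sec_theories} defines the theories and expresses the vacuum energy as a stationary control problem. Section \ref{sec_finite} establishes the large $N$ limit for finitely many modes. Section \ref{sec_renorm} removes the ultraviolet cutoff uniformly in the rank. Section \ref{sec_limit} treats the infinite volume limit, proves Theorem \ref{thm_main} and gives the applications. An appendix lists the standard facts that we use.

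\subsection{Notation and conventions}

We write $\herm{d}$ for the space of $d$-tuples of Hermitian $N$-by-$N$ matrices, and set
\[ \langle X,Y\rangle:=\sum_i\tr(X_iY_i),\qquad |X|_p:=\Bigl(\sum_i\tr|X_i|^p\Bigr)^{1/p}. \]
The largest of the operator norms of the $X_i$ is $|X|_\infty$. The same notation is used in a tracial von Neumann algebra. Gradients and Laplacians on $\herm{d}$ refer to $\langle-,-\rangle$. For a random tuple we put $\|X\|_p:=(\E|X|_p^p)^{1/p}$, and these exponents are always finite.

The letter $G$ denotes a GUE tuple, that is, a centered Gaussian vector in $\herm{d}$ with covariance $N^{-2}$. Brownian motion is normalized so that $B_t$ has the law of $\sqrt{t}\,G$. If $A$ is a centered Gaussian vector, the \emph{Wick ordering} of a polynomial $F(A)$ is the average of $F(A+\mathrm{i}A')$ over an independent copy $A'$.

Functions of one variable act on tuples componentwise, and
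\[ f_M(x):=\max(-M,\min(x,M)). \]
A \emph{trace polynomial} is a real-valued linear combination of products of normalized traces of monomials. A \emph{smooth word} is a product $g_1(X_{i_1})\cdots g_k(X_{i_k})$ with $g_j\in C_c^\infty(\mathbb{R})$. An \emph{observable} is the real part of a finite linear combination of traces of smooth words. Observables are bounded and $|\cdot|_2$-Lipschitz, uniformly in $N$.

Positive constants $C$, $c$ and $\delta$ may change from line to line. Unless we say otherwise, they do not depend on $N$.

\section{Matrix field theories}\label{sec_theories}

In this section we will define the renormalized Hamiltonian and give a variational formula for its lowest eigenvalue.

\subsection{The free theory}

Let $\omega:=(m^2-\Delta_{\tor})^{1/2}$, with symbol $\omega(k)$. Let $\Pi_\Lambda$ be the projection onto the Fourier modes with $\max_i|k_i|\leq\Lambda$. Cutoffs are always at least $2$.

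\begin{defi}
A \emph{system} consists of a standard probability space, a measurable measure-preserving flow, a filtration $(\mathscr{F}_t)_{t\in\mathbb{R}}$, and a cylindrical $\mathscr{F}_t$-Brownian motion $B$ in $L^2(\tor,\herm{q})$. We require the flow to translate the filtration and the increments of $B$ in time. A \emph{field} is an adapted $\herm{q}$-valued process $A(t,x)$ that the flow likewise translates in time.
\end{defi}

We write $\avg$ for the expectation combined with the average over $x\in\tor$, at any fixed time. For fields we set $\|A\|_p^p:=\avg|A|_p^p$ and $(A,A'):=\avg\langle A,A'\rangle$. For $u\geq0$ we define
\[ A^u(t):=A(t-u),\qquad A_u:=e^{-u\omega}A^u,\qquad (\E_uA)(t):=\E[A(t)\mid\mathscr{F}_{t-u}]. \]
The operator $D:=\partial_t+\omega$ has inverse $D^{-1}v=\int_0^\infty v_u\dd u$. If $Z=D^{-1}v$, then $Z-Z_u=\int_0^uv_r\dd r$. By stationarity $\partial_t$ is skew-adjoint, and it commutes with $\omega$. Hence
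\begin{equation}\label{eqn_sobolev}
\|DZ\|_2^2=\|\partial_tZ\|_2^2+\|\nabla Z\|_2^2+m^2\|Z\|_2^2,\qquad (DZ,Z)\geq m\|Z\|_2^2.
\end{equation}
Since $f_M$ is a contraction for $|\cdot|_2$, it follows that $\|Df_M(Z)\|_2\leq\|DZ\|_2$.

The \emph{free field} with cutoff $\Lambda$ is
\[ W(t):=\Pi_\Lambda\int_{-\infty}^te^{-(t-u)\omega}\dd B_u. \]
The difference $W(t)-W_u(t)$ is independent of $\mathscr{F}_{t-u}$. At each point $W$ has the law of $\sigma G$, where $\sigma^2:=|\tor|^{-1}\sum_k(2\omega(k))^{-1}$ and the sum runs over the modes below the cutoff.

\subsection{Interactions and counterterms}

\begin{defi}\label{def_interaction}
A \emph{coercive form} $Q$ of degree $2\ell\geq4$ is the trace of a homogeneous self-adjoint noncommutative polynomial of degree $2\ell$, such that $Q(X)\geq c|X|_{2\ell}^{2\ell}$ at all ranks. An \emph{interaction} is the trace $\tr P$ of a self-adjoint polynomial in $q$ variables whose top degree part is a coercive form $Q$. If $n=2$ we further require that $\ell=2$ and
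\[ \tr P(X)=Q(X)+\tfrac12\langle X,\mu X\rangle, \]
where $\mu$ is a real symmetric $q$-by-$q$ matrix of any signature.
\end{defi}

\begin{example}
The form $\lambda\sum_i\tr X_i^4-\lambda'\sum_{i,j}\tr[X_i,X_j]^2$ is coercive for all $\lambda>0$ and $\lambda'\geq0$. For $n=q=1$, any real polynomial of even degree at least four with positive leading coefficient defines an interaction.
\end{example}

It will be useful to allow two kinds of regularization.

\begin{defi}
A \emph{scheme} is a pair $(\Lambda,\Pi)$, where $\Pi$ is either $\Pi_\Lambda$ or the identity. We call the scheme \emph{sharp} in the first case and \emph{relaxed} in the second. In both cases $W$ has cutoff $\Lambda$.
\end{defi}

Fix a scheme and suppose that $n=2$. For a Gaussian field $A$, let $\wq'(A)$ and $\wq''(A)$ be the Wick orderings of the gradient and the Hessian of $Q$ at $A$. The latter is, at each point, a symmetric operator on $\herm{q}$. Define
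\begin{equation}\label{eqn_dressing}
Y:=\Pi\int_0^\infty e^{-u\omega}\wq'(e^{-u\omega}W)\dd u,\qquad \Psi:=D^{-1}Y.
\end{equation}
Put $\mathfrak{c}:=\E[\wq''(G)^2]$, an operator on $\herm{q}$, and
\begin{equation}\label{eqn_kappa}
\kappa(u,k):=\frac{1}{|\tor|^2}\sum_{k_1,k_2}\frac{e^{-u(\omega(k_1)+\omega(k_2)+\omega(k+k_1+k_2))}}{4\,\omega(k_1)\omega(k_2)}\,\Pi(k+k_1+k_2),
\end{equation}
where $k_1,k_2$ lie below the cutoff and $\Pi(\cdot)$ is the symbol of $\Pi$. The mass and vacuum counterterms are
\begin{equation}\label{eqn_counterterms}
a:=\mathfrak{c}\int_0^\infty\!\!\int_0^\infty\kappa(u_1+u_2,0)\dd u_1\dd u_2,\qquad a_0:=\tfrac12\|Y\|_2^2-\tfrac12\bigl(\wq''(W)\Psi,\Psi\bigr).
\end{equation}
These are the familiar ones: $a$ subtracts the sunset graph at zero momentum, and $a_0$ subtracts the vacuum graphs of second and third order in $Q$. If $n=1$, we set $Y$, $\Psi$, $a$ and $a_0$ equal to zero. In both dimensions the renormalized interaction is
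\[ V(X):=\E\Bigl[\tr P(X+\mathrm{i}\sigma G)+\tfrac12\bigl\langle X+\mathrm{i}\sigma G,a(X+\mathrm{i}\sigma G)\bigr\rangle\Bigr]+a_0, \]
with the pairing extended bilinearly. By Wick's theorem, $V$ is $Q$ plus a trace polynomial of lower degree whose coefficients are polynomials in $N^{-2}$.

For a continuous function $U$ on $\herm{d}$ that is bounded below, set
\[ H_N(U):=-\frac{1}{2N^2}\Delta+N^2U,\qquad \en_N(U):=N^{-2}\inf\operatorname{spec}H_N(U). \]
Now take the sharp scheme. Write $\phi=\sum_\alpha\eta_\alpha X_\alpha$ with $X_\alpha\in\herm{q}$, where the $\eta_\alpha$ are the orthonormal sines and cosines below the cutoff and $\omega\eta_\alpha=\omega_\alpha\eta_\alpha$.

\begin{defi}
The \emph{Hamiltonian} of the theory is $H_N(U_{N,\Lambda})$, where
\begin{equation}\label{eqn_potential}
U_{N,\Lambda}(X):=\tfrac12\sum_\alpha\bigl(\omega_\alpha^2|X_\alpha|_2^2-q\,\omega_\alpha\bigr)+\int_{\tor}V(\phi(x))\dd x.
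\end{equation}
The \emph{vacuum energy density} is $\en(N,\Lambda,L):=\en_N(U_{N,\Lambda})/|\tor|$. We obtain $U_{\infty,\Lambda}$ by setting $N^{-2}=0$ in the coefficients of \eqref{eqn_potential}.
\end{defi}

\subsection{The vacuum energy as a control problem}

A \emph{control} is a field $Z$, on any system, with $\|DZ\|_2+\|Z\|_{2\ell}<\infty$. Its \emph{cost} in a given scheme is
\[ \cost(Z):=\tfrac12\|DZ\|_2^2+\avg\,V(W+Z). \]
The next result is a version of a classical formula, cf. \cite{Holland}.

\begin{prop}\label{prop_control}
In the sharp scheme, $\en(N,\Lambda,L)$ is the infimum of $\cost(Z)$ over all controls with $Z=\Pi_\Lambda Z$.
\end{prop}

\begin{proof}
Let $H$ be the Hamiltonian and $\psi>0$ its normalized ground state. Let $\psi_0$ be the Gaussian ground state for $V=0$. Given a control $Z=\Pi_\Lambda Z$, the field $\phi=W+Z$ solves
\[ \mathrm{d}\phi=(-\omega\phi+DZ)\dd t+\Pi_\Lambda\mathrm{d}B. \]
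We apply \eqref{eqn_BD} conditionally on $\mathscr{F}_0$, together with the Feynman--Kac formula, to get
\[ t|\tor|\,\cost(Z)\geq-N^{-2}\,\E\log\bigl(\psi_0^{-1}e^{-tH}\psi_0\bigr)(\phi(0)). \]
The operator $e^{-H}$ maps $L^2$ to $L^\infty$, and $\log\psi_0(\phi(0))$ is integrable. Letting $t\to\infty$ gives $\cost(Z)\geq\en(N,\Lambda,L)$.

Conversely, let $\phi$ be the stationary ground state diffusion, which has drift $N^{-2}\nabla\log\psi$ and invariant density $\psi^2$. Extend its driving noise independently to the remaining modes. Then $Z:=\phi-W$ is a control with $DZ=N^{-2}\nabla\log(\psi/\psi_0)(\phi)$, and $N^2|\tor|\,\cost(Z)$ is the expectation of $H$ in the state $\psi$.
\end{proof}

We define $\tilde{\en}(N,\Lambda,L)$ to be the infimum of $\cost$ in the relaxed scheme, taken over all controls.

\subsection{Truncation}

A matrix may carry much of its potential energy on a small fraction of its eigenvalues. The following hole-filling argument lets us remove such eigenvalues without any convexity.

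\begin{lemma}\label{lem_truncate}
Let $Q$ be a coercive form of degree $2\ell$. For every random tuple or field $Z$ with $\|Z\|_{2\ell}<\infty$ and every $M_0\geq2$, there is an $M\in[M_0,M_0^2]$ such that
\[ \E\,Q(f_M(Z))\leq\E\,Q(Z)+CM_0^{-\delta}\|Z\|_{2\ell}^{2\ell}. \]
For a field, $\E$ is to be read as $\avg$. The constants depend only on $Q$.
\end{lemma}

\begin{proof}
Let $\nu$ be the sum of the expected spectral distributions of the $Z_i$, and put $\alpha(M):=\int_{|x|>M}x^{2\ell}\dd\nu$. Write $Z=f_M(Z)+R$. By H\"older's inequality, each mixed term in the expansion of $\E\,Q(Z)$ is at most $CM^j\|R\|_{2\ell-j}^{2\ell-j}$ for some $0<j<2\ell$. Coercivity and Young's inequality therefore give
\[ \E\,Q(f_M(Z))-\E\,Q(Z)\leq CM^{2\ell}\nu(|x|>M)-c\|R\|_{2\ell}^{2\ell}. \]
For $\lambda\geq2$ we have $\|R\|_{2\ell}^{2\ell}\geq2^{-2\ell}\alpha(\lambda M)$ and
\[ M^{2\ell}\nu(|x|>M)\leq\alpha(M)-\alpha(\lambda M)+\lambda^{-2\ell}\alpha(\lambda M). \]
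For a large fixed $\lambda$, the difference of energies is thus at most $C\alpha(M)-(C+c')\alpha(\lambda M)$, with $c'>0$. If this is nonpositive for some $M=\lambda^jM_0\leq M_0^2$, we are done. Otherwise $\alpha(\lambda^jM_0)$ decreases geometrically over this range, and the last such $M$ has the required property.
\end{proof}

Terms of lower degree are easier to handle. We have $\|Z-f_M(Z)\|_{\ell+1}^{\ell+1}\leq M^{1-\ell}\|Z\|_{2\ell}^{2\ell}$. Moreover, if we replace $Z$ by $Z'$ in a trace polynomial of degree less than $2\ell$, its expectation changes by at most
\begin{equation}\label{eqn_lower}
C\|Z-Z'\|_{\ell+1}\bigl(1+\|Z\|_{2\ell}+\|Z'\|_{2\ell}\bigr)^{2\ell-2}.
\end{equation}
Since $\frac{1}{\ell+1}+\frac{2\ell-2}{2\ell}<1$, this remains true for random matrix coefficients, with $C$ depending polynomially on finitely many of their $L^p$ norms.

\section{Finitely many modes}\label{sec_finite}

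In this section we will prove that $\en_N(U)$ converges for a fixed number $d$ of matrices. Constants may depend on $d$ and $U$.

\subsection{Fisher information}

If a random tuple $X\in\herm{d}$ has density $\rho$, its normalized Fisher information is
\[ I(X):=N^{-4}\int\frac{|\nabla\rho|_2^2}{\rho}=\sup_{\varphi}\E\bigl[2N^{-2}\operatorname{div}\varphi(X)-|\varphi(X)|_2^2\bigr], \]
where $\varphi$ runs over test vector fields. Using $\sqrt{\rho}$ as a trial state, we see that
\begin{equation}\label{eqn_rayleigh}
\en_N(U)=\inf_X\bigl[\tfrac18I(X)+\E\,U(X)\bigr].
\end{equation}

By a \emph{law} we mean the collection of moments of a bounded self-adjoint $d$-tuple $X$ in a tracial von Neumann algebra $\mathcal{A}$. The laws with $|X|_\infty\leq R$ form a compact metrizable space, on which trace polynomials and observables are continuous. A law is \emph{matricial} if it is a limit of laws of matrix tuples with bounded operator norms. By taking direct sums and padding with zeros, we may then choose approximating tuples at every rank.

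For a $d$-tuple $p$ of noncommutative polynomials, let
\[ \jac p(X):=\bigl(\partial_jp_i(X)\bigr)_{ij}\in\mathrm{M}_d(\mathcal{A}\otimes\mathcal{A}^{\mathrm{op}}) \]
be its matrix of free difference quotients. This matrix algebra acts on $\mathcal{A}^d$ by left and right multiplication, and $\jac p(X)$ acts as the derivative of $p$. It has the trace $\Tr A:=\sum_i(\tr\otimes\tr)(A_{ii})$ and the norm $|A|_2:=(\Tr A^*A)^{1/2}$. For matrices, $\Tr\jac p=N^{-2}\operatorname{div}p$.

\begin{defi}[Voiculescu \cite{VoiV}]
The \emph{free Fisher information} is
\[ \Phi^*(X):=\sup_p\bigl[2\Tr\jac p(X)-|p(X)|_2^2\bigr], \]
where $p$ runs over self-adjoint polynomial tuples.
\end{defi}

This is a lower semicontinuous function of the law. It is finite exactly when there is a self-adjoint tuple $\xi$ in $L^2(W^*(X))$ with $\langle\xi,p(X)\rangle=\Tr\jac p(X)$ for all $p$. We call $\xi$ the \emph{conjugate system}, and then $\Phi^*(X)=|\xi|_2^2$.

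\begin{theorem}\label{thm_finite}
Let $U$ be the sum of a coercive form, a trace polynomial of lower degree and an observable. Then
\[ \lim_{N\to\infty}\en_N(U)=\inf\bigl\{\tfrac18\Phi^*(\tau)+U(\tau):\tau\text{ is matricial}\bigr\}. \]
The same holds if the lower degree coefficients depend on $N$ and converge to those of $U$.
\end{theorem}

The last assertion follows from the first. Indeed, the trial tuple $G$ bounds \eqref{eqn_rayleigh} from above, so by coercivity $\|X\|_{2\ell}$ is bounded for all near minimizers $X$. We will prove the two inequalities in the first assertion separately.

\subsection{The lower bound}

\begin{lemma}\label{lem_noise}
Let $f$ be a Lipschitz function that is the identity on an interval. Let $\nu(X)$ be the total number of eigenvalues of the $X_i$ outside this interval, divided by $N$. If $G$ is independent of $X$ and $t>0$, then
\[ I\bigl(f(X)+\sqrt{t}\,G\bigr)\leq I(X)+2(1+\operatorname{Lip}f)^2\,t^{-1}\E\,\nu(X). \]
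\end{lemma}

\begin{proof}
We may assume that $I(X)<\infty$. Let $\xi:=-N^{-2}\nabla\log\rho(X)$, let $A$ be the derivative of the map $X\mapsto f(X)$, and put $X':=f(X)+\sqrt{t}\,G$. Integrating by parts in $X$ and in $G$ shows that $\zeta:=\xi+t^{-1/2}(1-A)G$ satisfies
\[ \E\langle\zeta,\varphi(X')\rangle=N^{-2}\E\operatorname{div}\varphi(X'). \]
Hence $I(X')\leq\|\zeta\|_2^2=I(X)+t^{-1}N^{-2}\E\|1-A\|_{\mathrm{HS}}^2$. The eigenvalues of $A$ are divided differences of $f$, and at most $2N^2\nu(X)$ of them differ from $1$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm_finite}]
After a truncation, this is the usual semicontinuity argument, cf. \cite{BCG,JekelPi}. Take tuples $X$ that attain \eqref{eqn_rayleigh} to within $1/N$. Fix $M_0$, choose $M$ by Lemma \ref{lem_truncate}, and set $X':=f_M(X)+M_0^{-1/2}G$. By Lemma \ref{lem_noise} and \eqref{eqn_lower},
\[ \tfrac18I(X')+\E\,U(X')\leq\en_N(U)+N^{-1}+CM_0^{-\delta}. \]

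Pass to a subsequence realizing $\liminf\en_N(U)$, along which the moments of $X'$ converge in distribution to those of a random matricial law $\tau$. This is possible because $|X'|_\infty\leq M_0^2+|G|_\infty$. The same bound shows that expectations of trace polynomials converge.

Now test $I(X')$ with $\varphi=\sum_j\chi_jp_j$, where the $\chi_j$ are trace polynomials and the $p_j$ are self-adjoint polynomial tuples. The derivatives of the $\chi_j$ contribute $O(N^{-2})$, so
\[ \liminf I(X')\geq\E\Bigl[2\sum_j\chi_j(\tau)\Tr\jac p_j-\Bigl|\sum_j\chi_j(\tau)p_j\Bigr|_2^2\Bigr], \]
where the right-hand side is evaluated in the law $\tau$. By density this holds for all bounded measurable functions $\chi_j$. Take indicator functions that select the best of $p_1,\ldots,p_k$, where $p_1=0,p_2,\ldots$ lists the tuples with rational coefficients. Monotone convergence gives $\liminf I(X')\geq\E\,\Phi^*(\tau)$. It remains to let $M_0\to\infty$.
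\end{proof}

\subsection{An almost stationary free evolution}

Formally, free Brownian motion with drift $-\xi/2$ preserves the law of $X$. The following lemma provides a substitute for this drift that can be evaluated on matrices.

\begin{lemma}\label{lem_step}
Let $X$ be a bounded tuple with conjugate system $\xi$, and let $S$ be a standard free semicircular tuple that is free from $X$. Given $\beta,\delta>0$, there is a self-adjoint polynomial tuple $b$ such that
\[ |b(X)|_\infty\leq\beta,\qquad|b(X)|_2^2\leq\tfrac14\Phi^*(X)+\delta,\qquad\bigl|b(X)+\tfrac12\xi\bigr|_1\leq\frac{\Phi^*(X)+1}{\beta}, \]
and such that $X_h:=X+hb(X)+\sqrt{h}\,S$ satisfies
\[ \Phi^*(X_h)\leq\Phi^*(X)+\delta h\quad\text{for all sufficiently small }h>0. \]
\end{lemma}

\begin{proof}
Define $\Gamma\in[0,\infty]$ to be the lower limit of $|\jac p(X)|_2$ as $p(X)\to\xi$ in $L^2$. We may restrict here to self-adjoint $p$, by taking self-adjoint parts. For a small $\eta>0$ choose such a $p$ with $|p(X)-\xi|_2\leq\eta$ and $|\jac p(X)|_2\leq\Gamma+\eta$.

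Take an interval containing $0$ and the spectra of the $p_i(X)$. Choose a real polynomial $g$ with $g(0)=0$, such that $|g'|\leq1$ and $|g-f_\beta|\leq\eta$ on this interval. Set $b_i:=-\frac12g(p_i)$ and $A:=\jac b(X)$. The first three inequalities hold for small $\eta$, because $|g(x)|\leq|x|$ and $|x-f_\beta(x)|\leq x^2/\beta$. The divided differences of $g$ are bounded by $1$, so the chain rule gives
\begin{equation}\label{eqn_jacbound}
|A|_2\leq\tfrac12(\Gamma+\eta).
\end{equation}

We first identify the conjugate system of $X_h$. The conjugate system of $(X,S)$ is $(\xi,S)$. Hence, for every polynomial tuple $r$,
\[ \langle\xi,r(X_h)\rangle=\Tr\bigl(\jac r(X_h)(1+hA)\bigr),\qquad\langle A^*S,r(X_h)\rangle=\sqrt{h}\,\Tr\bigl(A\,\jac r(X_h)\bigr). \]
The conjugate system of $X_h$ is therefore the projection of $\zeta:=\xi-\sqrt{h}\,A^*S$ onto $L^2(W^*(X_h))^d$. On matrices $A'$ with coefficients in $W^*(X)$, the map $A'\mapsto A'S$ is an isometry for $|\cdot|_2$. Its range, the first chaos, is orthogonal to $L^2(W^*(X))^d$. It follows that
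\begin{equation}\label{eqn_fisherstep}
\Phi^*(X_h)=\Phi^*(X)+h|A|_2^2-\inf_r|\zeta-r(X_h)|_2^2.
\end{equation}

Next we bound the last term from below. Put $X':=X+hb(X)$. For every $r$ there is a polynomial tuple $\bar{r}$ such that the projections of $r(X'+\sqrt{h}\,S)$ onto $L^2(W^*(X))^d$ and onto the first chaos are
\[ \bar{r}(X')\quad\text{and}\quad\sqrt{h}\,\jac\bar{r}(X')S \]
respectively. This is a form of Voiculescu's coalgebra identity \cite{VoiCoalg}. To check it, expand a monomial by the free Wick formula. Letters $S$ are paired by noncrossing arcs, no unpaired $S$ lies under an arc, and each outer arc with its contents becomes a scalar. The terms whose remaining letters all come from $X'$ define $\bar{r}(X')$. The first chaos consists of the same terms, with one of the remaining letters changed to $\sqrt{h}\,S$.

Consequently,
\[ |\zeta-r(X_h)|_2^2\geq|\xi-\bar{r}(X')|_2^2+h\,|A^*+\jac\bar{r}(X')|_2^2. \]
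Suppose that the left-hand side is $O(h)$ along a sequence $h\to0$, with $r$ depending on $h$. Then the polynomials $\tilde{r}:=\bar{r}\circ(\mathrm{id}+hb)$ satisfy $\tilde{r}(X)\to\xi$, and $\jac\tilde{r}(X)=\jac\bar{r}(X')(1+hA)$. Since $A$ is bounded, the definition of $\Gamma$ gives $\liminf|\jac\bar{r}(X')|_2\geq\Gamma$. By \eqref{eqn_fisherstep} we conclude that
\[ \limsup_{h\to0}\frac{\Phi^*(X_h)-\Phi^*(X)}{h}\leq|A|_2^2-\bigl(\Gamma-|A|_2\bigr)_+^2. \]
If $\Gamma=\infty$, this is $-\infty$. Otherwise it is at most $\Gamma\eta+\eta^2$ by \eqref{eqn_jacbound}, and this is less than $\delta$ for small $\eta$.
\end{proof}

We will also need the effect of this step on a smooth word $w$. It is given by
\begin{equation}\label{eqn_wordstep}
\tr w(X_h)=\tr w(X)+h\sum_i\tr\bigl(\mathcal{D}_iw(X)\,(b_i(X)+\tfrac12\xi_i)\bigr)+O(h^{3/2}),
\end{equation}
where $\mathcal{D}w$ is the cyclic gradient. For a polynomial $w$ this is Taylor's formula, since the second order term in $S$ is $\frac{h}{2}\Tr\jac\mathcal{D}w(X)$. It extends by power series to products of exponentials $e^{\mathrm{i}s_jX_{i_j}}$, whose $k$th derivatives are bounded by $(\sum_j|s_j|)^k$. Fourier inversion then gives it for smooth words. The same argument shows that $|\mathcal{D}w(X)|_\infty\leq C_w$ \emph{independently of $X$}.

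\subsection{The upper bound}

\begin{prop}\label{prop_penalty}
Let $\tau$ be a matricial law with $\Phi^*(\tau)<\infty$. Let $\mathscr{W}$ be a finite set of smooth words, let $\lambda>0$, and put
\[ F(X):=\lambda\sum_{w\in\mathscr{W}}|\tr w(X)-\tau(w)|. \]
Then $\limsup_{N\to\infty}\en_N(F)\leq\frac18\Phi^*(\tau)$.
\end{prop}

\begin{proof}
Let $M$ bound the operator norms in the law $\tau$. Fix $T>1$ and set
\[ \delta:=T^{-2},\qquad\beta:=C_0T^2,\qquad R:=M+\beta T+2\sqrt{T},\qquad\gamma:=\tfrac18\Phi^*(\tau)+2/T, \]
where $C_0$ is a large constant depending only on $F$ and $\tau$. For $x\in\herm{d}$ and $0\leq t\leq T$, define
\[ v^N_t(x):=-N^{-2}\log\E\exp\Bigl(-N^2\int_0^tF(x+B_u)\dd u-N^2R^{-1}|x+B_t|_2\Bigr). \]
These functions are nonnegative. Uniformly in $N$ and $t$, they are Lipschitz for $|\cdot|_2$ and bounded on $\{|x|_\infty\leq R\}$.

For a law $\varsigma$, let $v(t,\varsigma)$ be the upper limit of $v^N_{t'}(x)$ as $N\to\infty$, $t'\to t$ and the law of $x$ tends to $\varsigma$, subject to $|x|_\infty\leq R$. We set $v=-\infty$ if there are no such $x$. This relaxed limit, in the sense of \cite{BarPer}, is upper semicontinuous. Jensen's inequality gives $v(0,\varsigma)\leq\sqrt{d}$.

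We begin with a lower bound for $v(T,\tau)$. Put $g(y):=\exp(-N^2|y|_2/R)$, and let $\rho_1$ be the density of $B_1$. Since $F\geq0$, the Feynman--Kac formula gives
\[ e^{-N^2v_T^N(x)}=\bigl(e^{-TH_N(F)}g\bigr)(x)\leq\|\rho_1\|_{L^2}\|g\|_{L^2}\,e^{-(T-1)N^2\en_N(F)}. \]
In polar coordinates one finds that $\|\rho_1\|_{L^2}\|g\|_{L^2}\leq(CR)^{dN^2/2}$. As $\tau$ has approximating tuples at every rank,
\begin{equation}\label{eqn_longtime}
v(T,\tau)\geq(T-1)\limsup_{N\to\infty}\en_N(F)-d\log(CR).
\end{equation}

For the upper bound, let $\mathscr{K}$ be the set of pairs $(t,\varsigma)$, with $0\leq t\leq T$, that satisfy the following conditions:
\begin{enumerate}
\item[(a)] $\varsigma$ is the law of a tuple $X=X^\circ+\sqrt{t}\,S^\circ$, where $|X^\circ|_\infty\leq M+\beta t$ and each $S^\circ_i$ is a standard semicircular element (no freeness is assumed);
\item[(b)] $\Phi^*(\varsigma)\leq\Phi^*(\tau)+\delta t$ and $F(\varsigma)\leq\delta t$;
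\item[(c)] $v(T,\tau)\leq\gamma t+v(T-t,\varsigma)$.
\end{enumerate}
This set contains $(0,\tau)$. It is compact, by the compactness of bounded sets of laws and the semicontinuity of $\Phi^*$ and $v$. Choose $(t,\varsigma)\in\mathscr{K}$ with $t$ maximal. We claim that $t=T$.

Suppose not. Apply Lemma \ref{lem_step} to $X$, with $S$ free from $(X^\circ,S^\circ)$, and let $\varsigma_h$ be the law of $X_h$. We will show that $(t+h,\varsigma_h)\in\mathscr{K}$ for small $h$. Condition (a) holds because $\sqrt{t}\,S_i^\circ+\sqrt{h}\,S_i$ is semicircular of variance $t+h$. Condition (b) follows from Lemma \ref{lem_step} and \eqref{eqn_wordstep}, provided that $C_0$ was chosen large enough.

For (c), note that $v(T-t,\varsigma)>-\infty$. Choose sequences of ranks $N$, times $t'$ and tuples $x$ that realize this upper limit. We use the Markov property at time $h$, and apply \eqref{eqn_BD} with the constant drift $b(x)$. Writing $y:=x+hb(x)+B_h$, we obtain
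\[ v^N_{t'}(x)\leq\tfrac{h}{2}|b(x)|_2^2+\E\int_0^hF\bigl(x+ub(x)+B_u\bigr)\dd u+\E\,v^N_{t'-h}(y). \]
By asymptotic freeness, the law of $y$ tends to $\varsigma_h$ in probability. Since $|X_h|_\infty\leq R$, the same is true of $f_R(y)$, and $\E|y-f_R(y)|_2\to0$. We may therefore pass to the limit, which gives
\[ v(T-t,\varsigma)\leq h\bigl(\tfrac18\Phi^*(\varsigma)+\tfrac12\delta+F(\varsigma)\bigr)+O(h^{3/2})+v(T-t-h,\varsigma_h). \]
By (b), the expression in parentheses is strictly less than $\gamma$. Thus (c) holds for small $h$, contradicting maximality.

Hence $t=T$, and so $v(T,\tau)\leq\gamma T+\sqrt{d}$. Combine this with \eqref{eqn_longtime}, divide by $T$, and let $T\to\infty$. Since $\log R=O(\log T)$, the result follows.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm_finite}]
Let $\tau$ be matricial, with $\Phi^*(\tau)<\infty$ and operator norms at most $M$. Choose a real $f\in C_c^\infty(\mathbb{R})$ that is the identity on $[-M-1,M+1]$. Choose a smooth $g$ supported in this interval, with $0\leq g\leq1$ and $g=1$ on $[-M,M]$.

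Let $\mathscr{W}$ consist of the $g(X_i)$, the nonconstant monomials of degree at most $2\ell$ in the $f(X_i)$, and the smooth words occurring in $U$. Then
\[ \nu(X)+|U(f(X))-U(\tau)|\leq CF(X)/\lambda, \]
with $C$ independent of $\lambda$. For the observable part of $U$, we have used that passing from $X$ to $f(X)$ changes each factor of a smooth word by a bounded matrix of rank at most $N\nu(X)$.

Proposition \ref{prop_penalty} provides random tuples with $\frac18I(X)+\E\,F(X)\leq\frac18\Phi^*(\tau)+o(1)$. We use $f(X)+\sqrt{t}\,G$, with $t\leq1$, as a trial tuple in \eqref{eqn_rayleigh}. By Lemma \ref{lem_noise},
\[ \limsup_{N\to\infty}\en_N(U)\leq\tfrac18\Phi^*(\tau)+U(\tau)+C\bigl((\lambda t)^{-1}+\sqrt{t}\bigr). \]
Now let $\lambda\to\infty$ and then $t\to0$.
\end{proof}

\section{Renormalization at all ranks}\label{sec_renorm}

In this section we will remove the ultraviolet cutoff. All constants are independent of $N$, $L$ and the cutoffs. We write $x\lesssim y$ if $x\leq C(\log\Lambda)^Cy$, where $\Lambda$ is the largest cutoff under consideration. These logarithms will be harmless, since we always gain a power of the smaller cutoff.

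\begin{theorem}\label{thm_uv}
There are constants $A$, $C$ and $\delta$ such that, for all large $\Lambda_0$,
\[ |\en(N,\Lambda,L)-\tilde{\en}(N,\Lambda_0,L)|\leq C\Lambda_0^{-\delta}\quad\text{whenever }\Lambda_0^A\leq\Lambda\leq\Lambda_0^{2A}. \]
\end{theorem}

Given a scheme and a control $Z$, we will use the notation
\[ K:=Z+\Psi,\qquad v:=DK,\qquad\size:=1+\|v\|_2^2+\|K\|_{2\ell}^{2\ell}. \]
When two schemes are compared on the same system, primes refer to the second one. Most of our work goes into the following statement.

\begin{prop}\label{prop_transfer}
\leavevmode
\begin{enumerate}
\item\label{itm_apriori}
In any scheme $\cost(-\Psi)\lesssim1$, and every control $Z=\Pi Z$ with $\cost(Z)\lesssim1$ satisfies $\size\lesssim1$.
\item\label{itm_transfer}
Let $\Lambda_0$ be large and $\Lambda\geq3\Lambda_0$. Consider the schemes $(\Lambda_0,1)$ and $(\Lambda,\Pi_\Lambda)$, in either order. For every control $Z=\Pi_\Lambda Z$ with $\cost(Z)\lesssim1$, there is a control $Z'=\Pi_\Lambda Z'$ with
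\[ |\cost'(Z')-\cost(Z)|+\|Z'-Z\|_2\lesssim\Lambda_0^{-\delta}. \]
\end{enumerate}
\end{prop}

\subsection{Gaussian estimates}

Put $\vartheta(u):=(u+\Lambda^{-1})^{-1/2}$ if $n=2$, and $\vartheta(u):=1$ if $n=1$. At each point $e^{-u\omega}W$ is a multiple of a GUE tuple, and computing its variance gives $\|e^{-u\omega}W\|_p\lesssim\vartheta(u)$.

We will meet multilinear expressions built from matrix products, normalized traces and the operators $\Pi$ and $e^{-u\omega}$. Some of their inputs are \emph{legs} $e^{-u_i\omega}W$, all taken at the same time $t$, and we call $u_i$ the \emph{age} of the leg. By Wick's theorem, a product of two Wick ordered expressions is a sum over contractions of legs, with the remaining legs Wick ordered. We will use three rules.
\begin{enumerate}
\item[(G1)]
Each leg, whether or not it is contracted or Wick ordered, contributes a factor $\vartheta(u_i)$ to the $L^p$ norm, at an arbitrarily small cost in H\"older exponents. Indeed, contraction and Wick ordering are both averages over independent copies of the legs. So H\"older's inequality and \eqref{eqn_multipliers} apply.
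\item[(G2)]
If the other inputs are $\mathscr{F}_{t-r}$-measurable, then $\E_r$ acts on a Wick ordered expression by replacing $W$ with $W_r$. This increases the age of every uncontracted leg by $r$.
\item[(G3)]
Suppose that two schemes have cutoffs at least $\Lambda_0$, and put
\[ \varepsilon:=\Lambda_0^{-1/2}. \]
For $u\geq\varepsilon$, both $\|e^{-u\omega}(W-W')\|_p$ and the norm of $e^{-u\omega}(\Pi-\Pi')$ on $L^p$ are $O(e^{-mu}\Lambda_0^{-k})$ for every $k$. The first bound is a variance computation, and the second follows by interpolation from $L^2$. We will call the resulting errors \emph{negligible}.
\end{enumerate}

\subsection{Two spacetime dimensions}

\begin{proof}[Proof of Proposition \ref{prop_transfer} for $n=1$]
Write $V(W+Z)=Q(Z)+V_0(W,Z)$. Then $V_0$ has degree less than $2\ell$ in $Z$, and it is Wick ordered in $W$. By (G1) we have $|\avg\,V_0(W,Z)|\lesssim(1+\|Z\|_{2\ell})^{2\ell-1}$, and coercivity gives \eqref{itm_apriori}.

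For \eqref{itm_transfer}, take $Z':=Z$. We have $\|Z-Z_\varepsilon\|_2\leq\varepsilon\|DZ\|_2$, so interpolation with $L^{2\ell}$ gives $\|Z-Z_\varepsilon\|_{\ell+1}\lesssim\varepsilon^\delta$. By \eqref{eqn_lower} we may replace $Z$ with $Z_\varepsilon$ in $V_0$, at a cost $\lesssim\varepsilon^\delta$. By (G2) all legs then have age $\varepsilon$, and by (G3) the difference between the two schemes is negligible.
\end{proof}

\subsection{Three spacetime dimensions}

We now assume that $n=2$. We also write $Q$ for the symmetric multilinear form with $Q(X,X,X,X)=Q(X)$.

\subsubsection{The regularity of the dressing}

\begin{lemma}\label{lem_psi}
For every $R\geq\frac12$ there is a decomposition $\Psi=\Psi^{<R}+\Psi^{\geq R}$ with
\[ \|D\Psi^{<R}\|_p\lesssim R^{1/2}\quad\text{and}\quad\|\Psi^{\geq R}\|_p\lesssim R^{-1/2}. \]
The field $\Psi^{<R}$ is the same in all schemes with cutoff at least $R$.
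\end{lemma}

\begin{proof}
Let the legs of $Y$ have momenta $k_1,k_2,k_3$. Put $\omega_i:=\omega(k_i)$, $\omega_0:=\omega(k_1+k_2+k_3)$ and $\Omega:=\omega_1+\omega_2+\omega_3$. The integral in \eqref{eqn_dressing} produces the factor $(\omega_0+\Omega)^{-1}$. We decompose according to whether $\Omega<R$ or $\Omega\geq R$, and the last assertion is then clear.

The time correlation of the three legs is $e^{-\Omega|t|}$, so that $D^{-1}$ multiplies the variance by $\omega_0^{-1}(\omega_0+\Omega)^{-1}$. The squared $L^2$ norms of the scalar kernels of $D\Psi^{<R}$ and $\Psi^{\geq R}$ are therefore at most
\[ \frac{C}{|\tor|^3}\sum_{\Omega<R}\frac{1}{\omega_1\omega_2\omega_3\Omega^2}\lesssim R\quad\text{and}\quad\frac{C}{|\tor|^3}\sum_{\Omega\geq R}\frac{1}{\omega_0\omega_1\omega_2\omega_3\Omega^3}\lesssim R^{-1}. \]
Here we sum over dyadic ranges of $\Omega$. In the second sum we use $|\tor|^{-1}\sum_{k_3}(\omega_0\omega_3)^{-1}\lesssim1$, which follows from the Cauchy--Schwarz inequality. Now apply Lemma \ref{lem_chaos}.
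\end{proof}

In particular $\|\Psi\|_p\lesssim1$. Taking $R=1/u$ for $0<u\leq2$, we find that $\|\Psi-\Psi_u\|_p\lesssim u^{1/2}$. Likewise, if $\hat{Z}$ is any of $Z_u$, $Z^u$, $e^{-u\omega}Z$ or $\Pi_{1/u}Z$, then
\begin{equation}\label{eqn_increments}
\|Z-\hat{Z}\|_2\lesssim u^{1/2}\size^{1/2}\quad\text{and}\quad\|Z-\hat{Z}\|_3\lesssim u^{1/6}\size^{1/3}.
\end{equation}
The first bound uses \eqref{eqn_sobolev}. The second follows by interpolation with $\|Z\|_4\lesssim\size^{1/4}$.

\begin{lemma}\label{lem_theta}
The field $\Theta(u):=\E_u\bigl[\wq''(W)(\Psi-\Psi_u)\bigr]$ satisfies $\|\Theta(u)\|_2\lesssim u^{-1/2}$ for $0<u\leq1$.
\end{lemma}

\begin{proof}
We write $\Psi-\Psi_u=\int_0^uY_{u_1}\dd u_1$ and first condition at time $t-u_1$. This gives
\begin{equation}\label{eqn_theta}
\Theta(u)=\int_0^u\!\!\int_0^\infty\E_u\Bigl[\wq''(e^{-u_1\omega}W^{u_1})\,\Pi e^{-(u_1+u_2)\omega}\wq'(e^{-u_2\omega}W^{u_1})\Bigr]\dd u_2\dd u_1.
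\end{equation}
Put $r:=u-u_1$. By (G1) and (G2), the part of the integrand with $j$ contractions has norm
\begin{equation}\label{eqn_thetaterms}
\lesssim e^{-mu_2}\bigl(\vartheta(u_1)\vartheta(u_2)\bigr)^j\,\vartheta(u)^{2-j}\,\vartheta(r+u_2)^{3-j}.
\end{equation}
For $j=0,1,2$, integration over $u_2$ gives $u^{-1}r^{-1/2}$, $(u_1ur)^{-1/2}$ and $\vartheta(u_1)^2r^{-1/2}$ respectively, up to logarithms. Each of these has integral $\lesssim u^{-1/2}$ over $u_1\in(0,u)$.
\end{proof}

\subsubsection{A normal form for the cost}

For $0<s\leq1$, define an operator $\yop_s$ on fields and a Fourier multiplier $\alpha_s$ by
\begin{align*}
\yop_sA&:=\Pi\int_0^se^{-u\omega}\bigl[\wq''(e^{-u\omega}W)\,e^{-u\omega}A\bigr]\dd u,\\
\alpha_s(k)&:=\mathfrak{c}\int_0^s\!\!\int_0^s\kappa(u_1+u_2,k)\,e^{-(u_1+u_2)\omega(k)}\dd u_1\dd u_2.
\end{align*}
Since $\int_0^1\vartheta^2\lesssim1$, rule (G1) gives $\|\yop_sA\|_p\lesssim\|A\|_{p+1}$ for $p\geq2$. The operator $\mathfrak{c}$ is bounded uniformly in $N$. Indeed, by Wick's theorem it is a combination of the maps $X\mapsto X_j$ and $X\mapsto\tr X_j$, with coefficients polynomial in $N^{-2}$. Since $\kappa(u,k)\lesssim e^{-mu}\vartheta(u)^4$, the operators $a$ and $\alpha_s$ have norm $\lesssim1$ on $L^2$.

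\begin{lemma}\label{lem_normal}
For every control $Z=\Pi Z$ and every $0<s\leq1$,
\[ \Bigl|\cost(Z)-\tfrac12\|v+\yop_sZ\|_2^2-\rest_s(Z)\Bigr|\lesssim s^{1/12}\size^{15/16}, \]
where
\begin{align*}
\rest_s(Z):={}&\avg\,Q(Z)+4\,\avg\,Q(W_s,Z_s,Z_s,Z_s)+\bigl(\wq''(W_s)(\tfrac12K_s-\Psi_s),K_s\bigr)\\
&+(\mu W_s,K_s)+\tfrac12(\mu Z,Z)+\bigl(aW_s-\Theta(s),K_s\bigr)+\tfrac12\bigl((a-\alpha_s)Z,Z\bigr).
\end{align*}
\end{lemma}

\begin{proof}
Expand $V(W+Z)$ in powers of $Z$. Writing $Z=\int_0^\infty(DZ)_u\dd u$ and using (G2) and stationarity, we find that $(\wq'(W),Z)=(Y,DZ)$. Now substitute $Z=K-\Psi$ and complete the square. The constant terms cancel against $a_0$, and $\Psi$ is orthogonal to the first Wiener chaos. What remains is
\begin{multline}\label{eqn_expanded}
\cost(Z)=\tfrac12\|v\|_2^2+\tfrac12\bigl(\wq''(W)K,K\bigr)-\bigl(\wq''(W)\Psi,K\bigr)+\bigl((a+\mu)W,K\bigr)\\
+\tfrac12\bigl((a+\mu)Z,Z\bigr)+4\,\avg\,Q(W,Z,Z,Z)+\avg\,Q(Z).
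\end{multline}

We first treat the three terms containing $K$. The field $K_u$ is $\mathscr{F}_{t-u}$-measurable, and $\partial_uK_u=-v_u$. Hence
\begin{align*}
\tfrac12\bigl(\wq''(W)K,K\bigr)&=\tfrac12\bigl(\wq''(W_s)K_s,K_s\bigr)+\int_0^s\bigl(\wq''(W_u)K_u,v_u\bigr)\dd u,\\
\bigl(\wq''(W)\Psi,K\bigr)&=\bigl(\wq''(W_s)\Psi_s+\Theta(s),K_s\bigr)+\int_0^s\bigl(\wq''(W_u)\Psi_u+\Theta(u),v_u\bigr)\dd u,\\
\bigl((a+\mu)W,K\bigr)&=\bigl((a+\mu)W_s,K_s\bigr)+\int_0^s\bigl((a+\mu)W_u,v_u\bigr)\dd u.
\end{align*}
The integrals involving $\Theta(u)$ and $(a+\mu)W_u$ are $\lesssim s^{1/2}\size^{1/2}$ in absolute value. By stationarity and the identity $\Pi v=v$, the other two contribute exactly $(\yop_sZ,v)$ to \eqref{eqn_expanded}.

Completing the square a second time produces the term $-\frac12\|\yop_sZ\|_2^2$. Put $r:=s^{1/2}$. By \eqref{eqn_increments}, replacing $Z$ with $Z^r$ in this term costs $\lesssim r^{1/6}\size^{7/12}$. Now expand the product of the two factors $\wq''$ and apply $\E_r$. The part with $j$ contractions is
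\[ \lesssim\size^{1/2}\vartheta(r)^{4-2j}\Bigl(\int_0^s\vartheta(u)^j\dd u\Bigr)^2, \]
which is $\lesssim s^{1/2}\size^{1/2}$ for $j=0,1$. The double contraction of two factors $\wq''$ is $\mathfrak{c}$ times the square of the scalar covariance of their legs. By \eqref{eqn_kappa}, the part of $\|\yop_sZ^r\|_2^2$ with $j=2$ is therefore $(\alpha_sZ^r,Z^r)=(\alpha_sZ,Z)$.

It remains to treat the cubic term. We telescope over $u=s,s/2,s/4,\ldots$ and apply (G2). This writes
\[ \avg\,Q(W,Z,Z,Z)-\avg\,Q(W_s,Z_s,Z_s,Z_s) \]
as a sum having, for each $u$, three terms of the form
\[ \avg\,Q\bigl(W_{u/2},Z_{u/2}-Z_u,Z_{u'},Z_{u''}\bigr),\qquad u',u''\in\{u/2,u\}. \]
We split the increment using $Z=K-\Psi$. Interpolation between $L^2$ and $L^4$ gives $\|K_{u/2}-K_u\|_{16/7}\lesssim u^{3/4}\size^{7/16}$. By H\"older's inequality with exponents $16,\frac{16}{7},4,4$, the contribution of $K$ is $\lesssim u^{1/4}\size^{15/16}$.

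For the contribution of $\Psi$, put $r:=2u^{1/2}$. Since $\|W_{u/2}\|_p\|\Psi_{u/2}-\Psi_u\|_p\lesssim1$, we may replace $Z_{u'}$ and $Z_{u''}$ with $Z_r$, at a cost $\lesssim u^{1/12}\size^{7/12}$. We are left with
\[ \int_{u/2}^u\avg\,Q(W_{u_1},Y_{u_1},Z_r,Z_r)\dd u_1. \]
Insert \eqref{eqn_dressing}, expand by Wick's theorem and apply $\E_r$. There is either no contraction or one, so the result is
\[ \lesssim\size^{1/2}\,u\int_0^\infty\Bigl(\vartheta(r)\vartheta(\tfrac{r}{2}+u_2)^3+\vartheta(\tfrac{u}{2})\vartheta(u_2)\vartheta(\tfrac{r}{2}+u_2)^2\Bigr)\dd u_2\lesssim u^{1/4}\size^{1/2}. \]
Summing over $u$ completes the proof.
\end{proof}

\subsubsection{Changing the scheme}

The counterterm $a$ was chosen to make the following lemma true.

\begin{lemma}\label{lem_stable}
Consider two schemes with cutoffs at least $\Lambda_0$, and suppose that $2\varepsilon\leq s\leq1$. If $Z$ and $Z'$ are controls with $\size,\size'\lesssim1$, then
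\[ |\rest_s(Z)-\rest'_s(Z')|\lesssim s^{-1}\|K-K'\|_4+s^{-2}\varepsilon^{1/4}. \]
\end{lemma}

\begin{proof}
Each term of $\rest_s$ is a sum of multilinear forms in $K$ and $\Psi$, of norm $\lesssim s^{-1}$ on $L^4$. By Lemma \ref{lem_psi} we have $\|\Psi-\Psi'\|_4\lesssim\varepsilon$. We may thus keep $K$ and $\Psi$ fixed and change only the coefficients. By (G3) the effect is negligible, except in the last two terms of $\rest_s$.

Consider first the parts of $\Theta(s)$ with $j=0$ or $1$ contractions. In \eqref{eqn_theta}, the region $u_1,u_2\geq\varepsilon$ depends negligibly on the scheme. By \eqref{eqn_thetaterms}, the remaining region contributes $\lesssim s^{-1}\varepsilon^{1/4}$ in either scheme. For $j=1$ and $u_2\leq\varepsilon$ we use here that $(r+u_2)^{-1}\leq r^{-3/4}u_2^{-1/4}$.

The part with two contractions contributes $(\beta_sW_s,K^s)$ to $(\Theta(s),K_s)$, where
\[ \beta_s(k):=\mathfrak{c}\int_0^s\!\!\int_0^\infty\kappa(u_1+u_2,k)\,e^{-(s-u_1+u_2)\omega(k)}\dd u_2\dd u_1. \]
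Also $(aW_s,K_s)=(ae^{-s\omega}W_s,K^s)$. We claim that the multipliers $a-\alpha_s$ and $ae^{-s\omega}-\beta_s$ change by $\lesssim\min(1,\varepsilon\omega(k))$ between the two schemes. This will finish the proof, because $\|\omega W_s\|_2\lesssim s^{-3/2}$, while $\|\min(1,\varepsilon\omega)Z\|_2\lesssim\varepsilon^{1/2}$ by \eqref{eqn_increments}.

Both multipliers are $\lesssim1$, and both are integrals over $(u_1,u_2)$. Outside the square $[0,\varepsilon]^2$, the dependence of $\kappa$ on the scheme is negligible. On the square we may set $u_1=u_2=0$ in the exponential factors that accompany $\kappa$, at a cost $\lesssim\varepsilon\omega(k)$. The claim therefore follows once we know that, in each scheme,
\begin{equation}\label{eqn_sunset}
\int_0^\varepsilon\!\!\int_0^\varepsilon|\kappa(u_1+u_2,k)-\kappa(u_1+u_2,0)|\dd u_1\dd u_2\lesssim\varepsilon\omega(k).
\end{equation}

The function $\omega$ is $1$-Lipschitz. Hence the exponential in \eqref{eqn_kappa} contributes $\lesssim u|k|\vartheta(u)^4\leq|k|/u$ to $|\kappa(u,k)-\kappa(u,0)|$, and this has integral $O(\varepsilon|k|)$ over the square. In a sharp scheme with cutoff $\Lambda$ we must also consider the symbol of $\Pi$. We may assume that $|k|\leq\Lambda/2$, as \eqref{eqn_sunset} is trivial otherwise. The symbol changes only if $k_1+k_2$ lies within $|k|$ of the boundary of the cutoff region. Then one of the two momenta, say $k_1$, has length at least $\Lambda/4$. The integrals over $u_1,u_2$ give $O(\Lambda^{-2})$, the normalized sum over $k_1$ gives $O(1+|k|)$, and that over $k_2$ gives $O(\Lambda)$. The total is $O(\omega(k)/\Lambda)$, which proves \eqref{eqn_sunset}.
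\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_transfer} for $n=2$]
Both $(\yop_1Z,v)$ and $\rest_1(Z)-\avg\,Q(K)$ are $\lesssim\size^{3/4}$ in absolute value, as is $\|\yop_1Z\|_2^2$. Lemma \ref{lem_normal} with $s=1$ therefore gives
\[ \bigl|\cost(Z)-\tfrac12\|v\|_2^2-\avg\,Q(K)\bigr|\lesssim\size^{15/16}. \]
By coercivity, this proves \eqref{itm_apriori}.

For \eqref{itm_transfer}, we will modify $K$ so that the square in Lemma \ref{lem_normal} is nearly unchanged. Set
\[ s:=\varepsilon^{1/300},\qquad\bar{Z}:=\Pi_{\Lambda_0}f_{1/s}(Z),\qquad F:=(\yop_s-\yop'_s)\bar{Z},\qquad\chi:=D^{-1}F, \]
and define $K':=K+\chi$ and $Z':=K'-\Psi'$. In the relaxed scheme, $\Psi$ and $\yop_s\bar{Z}$ only have modes below $3\Lambda_0$. Hence $Z'=\Pi_\Lambda Z'$.

By \eqref{itm_apriori} we have $\size\lesssim1$. From \eqref{eqn_increments} and \eqref{eqn_multipliers} we obtain
\[ \|\bar{Z}\|_4\lesssim1,\qquad\|\bar{Z}\|_9\lesssim s^{-1},\qquad\|Z-\bar{Z}\|_3\lesssim s^{1/3},\qquad\|\bar{Z}-\bar{Z}^r\|_3\lesssim r^{1/6}. \]
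The last bound holds because $\Pi_{\Lambda_0}f_{1/s}$ is a contraction on $L^2$. It follows that $\|F\|_2\lesssim1$ and $\|\chi\|_8\lesssim s^{-1}$.

Although $F$ is not small, it oscillates rapidly in time, and this makes $\chi$ small. Take $r:=\varepsilon^{1/2}$. Replacing $\bar{Z}$ with $\bar{Z}^r$ changes $F$ by $\lesssim r^{1/6}$ in $L^2$. After this replacement, (G2) applies to $\E_rF$. The range $u\leq\varepsilon$ in the definitions of $\yop_s$ and $\yop'_s$ then contributes $\lesssim\varepsilon/r$. Over the range $u\geq\varepsilon$ the difference is negligible. Thus $\|\E_rF\|_2\lesssim\varepsilon^{1/12}$, and by \eqref{eqn_sobolev},
\[ m\|\chi\|_2^2\leq(F,\chi)=(F,\chi-\chi_r)+(\E_rF,\chi_r)\lesssim r+\varepsilon^{1/12}. \]
Interpolating with $L^8$ gives $\|\chi\|_4\lesssim s^{-1}\varepsilon^{1/72}\leq s^2$. In particular $\size'\lesssim1$ and $\|Z'-Z\|_4\lesssim s^2$.

Finally,
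\[ (v'+\yop'_sZ')-(v+\yop_sZ)=\yop'_s(Z'-\bar{Z})-\yop_s(Z-\bar{Z}), \]
and this has $L^2$ norm $\lesssim s^{1/3}$. Lemmas \ref{lem_normal} and \ref{lem_stable} now give $|\cost'(Z')-\cost(Z)|\lesssim s^{1/12}$.
\end{proof}

\subsection{Comparison of the vacuum energies}

\begin{proof}[Proof of Theorem \ref{thm_uv}]
We apply Proposition \ref{prop_transfer}\eqref{itm_transfer} to a nearly optimal control in the sharp scheme. By Proposition \ref{prop_control}, this gives $\tilde{\en}(N,\Lambda_0,L)\leq\en(N,\Lambda,L)+C\Lambda_0^{-\delta}$. The reverse inequality follows in the same way, once we find a control in the relaxed scheme that is optimal to within $C/\Lambda_0$ and has all its modes below $\Lambda$.

Let $Z$ be optimal to within $1/\Lambda_0$ in the relaxed scheme. By Proposition \ref{prop_transfer}\eqref{itm_apriori} and the bound $\|Y\|_2\lesssim\Lambda_0^{1/2}$, we have $\|DZ\|_2+\|Z\|_{2\ell}\leq C\Lambda_0$. The coefficients of $V(W+Z)$, viewed as a polynomial in $Z$, are $O(\Lambda_0^C)$ in every $L^p$.

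First replace $Z$ with $f_M(Z)$, where $M\in[M_0,M_0^2]$ is given by Lemma \ref{lem_truncate}. By that lemma, \eqref{eqn_sobolev} and \eqref{eqn_lower}, the cost increases by at most $C\Lambda_0^CM_0^{-\delta}$. This is at most $C/\Lambda_0$ if $M_0$ is a sufficiently large fixed power of $\Lambda_0$.

Next replace $f_M(Z)$ with $\Pi_\Lambda f_M(Z)$. This does not increase $\|DZ\|_2$. The change in the control is $O(\Lambda_0/\Lambda)$ in $L^2$ and $O(M_0^2)$ in $L^{4\ell}$. By interpolation and H\"older's inequality, the cost increases by at most $C\Lambda_0^C\Lambda^{-\delta}$. This is at most $C/\Lambda_0$ if $A$ is large enough.
\end{proof}

\section{The large $N$ limit}\label{sec_limit}

In this section we will combine the preceding results and draw some consequences for the vacuum state.

\subsection{Infinite volume}

In the relaxed scheme a control may be cut off in space, so that the infinite volume limit becomes a matter of gluing.

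\begin{lemma}\label{lem_volume}
Fix $\Lambda_0$. If some or all of the side lengths tend to infinity while the others remain fixed, then $\tilde{\en}(N,\Lambda_0,L)$ converges uniformly in $N$.
\end{lemma}

\begin{proof}
We treat the case in which all sides grow. Otherwise, the same construction is applied in the growing directions only. Constants may now depend on $\Lambda_0$.

The coefficients of $V$ are polynomials in $N^{-2}$ and in finitely many Riemann sums of bounded, compactly supported, piecewise continuous functions. They therefore converge as $L\to\infty$, uniformly in $N$. The field $W$ is the convolution of the noise with the scalar kernel
\[ |\tor|^{-1}\sum_ke^{-u\omega(k)+\mathrm{i}k\cdot x},\qquad u>0, \]
which we restrict to the fundamental domain centered at $0$. This kernel converges pointwise, and its $L^2$ norm converges to that of the limit. Hence it converges in $L^2(\mathbb{R}_+\times\mathbb{R}^n)$.

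Let $\tor$ and $\tor'$ be two large tori, and let $Z$ be a nearly optimal control on $\tor$. Then $\|DZ\|_2+\|Z\|_{2\ell}\leq C$. We translate $(B,Z)$ by an independent uniform element of $\tor$, which we adjoin to every $\mathscr{F}_t$. Its law is then translation invariant. By \eqref{eqn_sobolev} the cost is the average of a local density, whose expectation is now the same at every point.

Fix a cube of side $R$ in $\tor$. Choose a function $0\leq\theta\leq1$ supported in the cube, with $|\nabla\theta|\leq2$, that equals $1$ at distance at least $1$ from its boundary. Pack $\tor'$ with disjoint cubes of side $R$, leaving uncovered a fraction of the volume that tends to zero as $L'\to\infty$. On each cube place an independent copy of $\theta Z$ and of the restriction of $B$ to the original cube. On the remainder use independent noise and the zero control. This defines a system on $\tor'$ and a control $Z'$.

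Consider a point of one of the cubes at distance at least $\sqrt{R}$ from its boundary. There, the difference between $W'$ and the corresponding copy of $W$ is a multiple of a GUE tuple. By the convergence of the kernels, its variance tends to zero as $L,L'\to\infty$ and then $R\to\infty$. By H\"older's inequality, the expected cost density at such a point is $\cost(Z)+o(1)$. At all other points it is bounded, and those points fill a vanishing fraction of the volume. Thus
\[ \limsup_{L,L'\to\infty}\,\sup_N\bigl[\tilde{\en}(N,\Lambda_0,L')-\tilde{\en}(N,\Lambda_0,L)\bigr]\leq0. \]
Exchanging $L$ and $L'$ gives the uniform Cauchy criterion.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Apply Theorem \ref{thm_uv} with $\Lambda_0=\Lambda^{1/A}$. For large $\Lambda$ and $\Lambda\leq\Lambda'\leq\Lambda^2$, it gives
\[ |\en(N,\Lambda,L)-\en(N,\Lambda',L)|\leq C\Lambda^{-\delta/A}. \]
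Summing along $\Lambda,\Lambda^2,\Lambda^4,\ldots$ shows that $\en(N,\Lambda,L)$ converges at a polynomial rate, uniformly in $N$ and $L$. By Theorem \ref{thm_uv} again, $\tilde{\en}(N,\Lambda_0,L)$ converges uniformly to the same limit as $\Lambda_0\to\infty$. Together with Lemma \ref{lem_volume}, this proves \eqref{itm_uniform}.

Now fix $\Lambda$ and a finite $L$. The top degree part of $U_{N,\Lambda}$ is $\int_{\tor}Q(\phi(x))\dd x$. This is a coercive form in the modes $X_\alpha$, because $X_\alpha=\int_{\tor}\eta_\alpha\phi$. The other coefficients converge to those of $U_{\infty,\Lambda}$. By Theorem \ref{thm_finite},
\[ \lim_{N\to\infty}\en(N,\Lambda,L)=\frac{1}{|\tor|}\inf_\tau\Bigl[\tfrac18\Phi^*(\tau)+U_{\infty,\Lambda}(\tau)\Bigr]. \]
Since the limits in \eqref{itm_uniform} are uniform, statements \eqref{itm_limit} and \eqref{itm_formula} follow.
\end{proof}

\subsection{Condensates and the master field}

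Write $\tr P=Q+\sum_{j=1}^k\lambda_j\tr p_j$, where the $p_j$ are self-adjoint polynomials of lower degree, homogeneous quadratic if $n=2$. The \emph{condensate} of $p_j$ is the ground state expectation of the Wick ordered field ${:}\tr p_j(\phi(x)){:}$.

\begin{cor}\label{cor_condensates}
Fix $Q$ and $L\in[1,\infty]^n$. For Lebesgue almost every $(\lambda_1,\ldots,\lambda_k)$, the condensate of each $p_j$ converges to $\partial\en(\infty,L)/\partial\lambda_j$ in the joint limit of Theorem \ref{thm_main}\eqref{itm_limit}.
\end{cor}

\begin{proof}
The counterterms \eqref{eqn_counterterms} do not depend on the $\lambda_j$. Hence $\en(N,\Lambda,L)$ is concave in these parameters. As the ground state is simple, its partial derivatives are the condensates. The limit is concave and so is differentiable almost everywhere. At each point of differentiability the derivatives converge.
\end{proof}

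To describe the whole vacuum, fix a finite $L$. Let $O_1,O_2,\ldots$ be any sequence of observables with $|O_j|\leq1$, each depending on finitely many of the modes $X_\alpha$. We may choose this sequence so that its span is uniformly dense in the space of all observables. For $g\in\ell^1$, add $|\tor|\sum_jg_jO_j$ to the potential \eqref{eqn_potential}, omitting those terms that involve modes above the cutoff.

\begin{theorem}\label{thm_master}
For every interaction there is a dense $G_\delta$ set of $g\in\ell^1$ with the following property. In the ground state of the perturbed Hamiltonian, every $O_j$ converges in probability to a constant as $N,\Lambda\to\infty$. In particular, the vacuum expectations of all products of the $O_j$ converge and factorize.
\end{theorem}

\begin{proof}
Suppose first that $g$ has finite support. For large cutoffs, the perturbation adds to $\cost(Z)$ a bounded term that does not depend on the scheme and is Lipschitz for $\|\cdot\|_2$. Each modification of a control in the proof of Theorem \ref{thm_uv} is $O(\Lambda_0^{-\delta})$ in this norm. That theorem therefore remains valid, with constants depending on $g$ and $L$. Theorem \ref{thm_finite} also allows for observables. So the perturbed energy density converges as $N,\Lambda\to\infty$, to a limit $\en(g)$.

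The energy densities are concave and $1$-Lipschitz on $\ell^1$, so this convergence extends to all $g$. By Mazur's theorem, $\en$ is G\^ateaux differentiable on a dense $G_\delta$ set. Fix $g$ in this set and an index $j$. Consider any sequence of normalized states whose energy densities tend to $\en(g)$. Using them as trial states at nearby values of $g_j$, we see that their expectations of $O_j$ tend to $\partial_j\en(g)$.

Let $\psi$ be the ground state of the perturbed Hamiltonian $H$, with eigenvalue $E$. If $\theta$ is a smooth function on $[-1,1]$, then
\[ \bigl\langle\theta(O_j)\psi,(H-E)\,\theta(O_j)\psi\bigr\rangle_{L^2}=\frac{1}{2N^2}\int|\nabla\theta(O_j)|_2^2\,\psi^2=O(N^{-2}). \]
Suppose that for some $\eta>0$, along a subsequence, the event $O_j\geq\partial_j\en(g)+2\eta$ has probability bounded away from zero. Choose $\theta$ equal to $1$ on this range and equal to $0$ below $\partial_j\en(g)+\eta$. After normalization, the states $\theta(O_j)\psi$ have energy densities tending to $\en(g)$. Their expectations of $O_j$ are at least $\partial_j\en(g)+\eta$, which is a contradiction. Deviations in the other direction are excluded in the same way.
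\end{proof}

\appendix
\section{Some standard facts}

We collect here the results that were used above.

H\"older's inequality and the interpolation inequalities hold for the norms $|\cdot|_p$ and $\|\cdot\|_p$, with constants independent of $N$. If $f$ is Lipschitz, then $X\mapsto f(X)$ is Lipschitz for $|\cdot|_2$ with the same constant. Its derivative is symmetric, and the eigenvalues of the derivative are the divided differences of $f$ at pairs of eigenvalues of $X$.

For $1<p<\infty$ and any field $A$, we have
\begin{equation}\label{eqn_multipliers}
\|e^{-u\omega}A\|_p\leq e^{-mu}\|A\|_p\quad\text{and}\quad\|\Pi_\Lambda A\|_p\leq C_p\|A\|_p.
\end{equation}
The first bound holds because $e^{-u\omega}$ is subordinate to the heat semigroup, and so is convolution with a positive kernel of mass $e^{-mu}$. For the second, $\Pi_\Lambda$ is a product of differences of modulated Riesz projections. The Riesz projection is bounded on $L^p$ with values in the Schatten class $S_p$ \cite{Bourgain}.

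Let $F$ be a measurable functional of a Brownian path that is bounded below. Let $v$ be a square integrable drift, progressively measurable for any filtration in which $B$ is a Brownian motion. Then
\begin{equation}\label{eqn_BD}
-N^{-2}\log\E\,e^{-N^2F(B)}\leq\E\Bigl[F\Bigl(B+\int_0^\cdot v(u)\dd u\Bigr)+\tfrac12\int|v(u)|_2^2\dd u\Bigr].
\end{equation}
This is the elementary half of the Bou\'e--Dupuis formula \cite{BoueDupuis,Lehec}.

The operator norm $|G|_\infty$ has all moments bounded uniformly in $N$, and it tends to $2$ in probability. Suppose that deterministic tuples $x$ with bounded operator norms converge in law to $X$. Then $(x,G)$ converges in law, in probability, to $(X,S)$, where $S$ is a standard free semicircular tuple that is free from $X$ \cite[Ch.~5]{AGZ}. If $X$ has conjugate system $\xi$, then $(X,S)$ has conjugate system $(\xi,S)$ \cite[\S3]{VoiV}.

\begin{lemma}\label{lem_chaos}
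Let $F$ be the Wick ordered integral of a scalar kernel $f\in L^2$ against a matrix product of three components of the noise $\mathrm{d}B$. Then $\|F\|_p\leq C_p\|f\|_{L^2}$, uniformly in $N$.
\end{lemma}

\begin{proof}
We may assume that $p=2k$. By Wick's theorem, $\E\tr(F^*F)^k$ is a sum over those pairings of the $6k$ legs in which no factor is paired with itself. Each pairing contributes a matrix factor, equal to $0$ or to a nonpositive power of $N$, times a complete contraction of $2k$ copies of $f$ or $\bar{f}$. Repeated use of the Cauchy--Schwarz inequality bounds this contraction by $\|f\|_{L^2}^{2k}$.
\end{proof}

\end{document}
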